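\documentclass[a4paper,11pt,leqno]{article}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amsmath,amsthm,amssymb,mathrsfs}
\usepackage[shortlabels]{enumitem}
\usepackage[textwidth=16.1cm,centering]{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{step}{Step}
\newtheorem{remark}{Remark}

\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\spt}{spt}
\DeclareMathOperator{\dive}{div}
\DeclareMathOperator{\sech}{sech}
\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\e}{\mathbf{e}}
\newcommand{\Q}{\mathbf{Q}}
\newcommand{\M}{\mathbf{M}}
\newcommand{\F}{\mathscr{F}}
\renewcommand{\H}{\mathscr{H}}
\renewcommand{\d}{\mathrm{d}}
\newcommand{\mres}{\mathbin{\llcorner}}

\title{Planar Allen-Cahn systems: a necessary and sufficient condition
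for integrality of the limiting interface}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider Allen-Cahn systems on planar domains, with an arbitrary potential
having finitely many non-degenerate wells and with a forcing term bounded in the
natural $L^2$ sense. As $\eps\to0$, the potential energy concentrates on a
rectifiable varifold. We determine its possible densities. They are exactly the
sums of the tensions along finite chains of \emph{walls}, that is, of entire
solutions which tend uniformly to a well on each side of a line. Hence integrality
holds for all sequences of critical points if and only if it holds for the
tensions of walls. We deduce integrality for an open class of fully coupled
potentials, which contains every two-well potential whose Hessian is softer in one
fixed direction than in all the orthogonal ones. In the opposite direction, a
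non-degenerate unstable connection with simple first eigenvalue produces a
continuum of densities, and a continuum can occur even among stable solutions.
The description of the densities applies to ferronematics for every value of the
coupling constant.
\end{abstract}

\section*{Introduction}

When the thickness $\eps$ of the interface tends to zero, critical points of the
scalar Allen-Cahn energy concentrate on a stationary varifold whose density is an
integer multiple of the energy of the one-dimensional transition. This is the
theorem of Hutchinson and Tonegawa~\cite{HT}. In low dimensions, integrality
survives forcing terms of $L^2$ type~\cite{NT,RS}. The proofs rest on Modica's
gradient estimate~\cite{Modica} or on substitutes for it, and that estimate is
false for general systems~\cite{Smyrnelis}.

Bethuel~\cite{B} showed that, in the plane, the potential energy of a system still
concentrates on a stationary rectifiable varifold. Its density, however, need not
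be quantised: there are periodic solutions which are not one-dimensional, and they
give rise to infinitely many values~\cite{B,BLO}. Positive results have been
confined to particular potentials. Laux and Takasao~\cite{LT} obtained a Brakke
flow in the limit for a specially chosen class. Dipasquale and Tonegawa~\cite{DT}
proved integrality for the ferronematic model of~\cite{CDS} at strong coupling, by
showing that one component is so small that the scalar theory applies. They
proposed, as a long-term goal, to find conditions under which the limiting
interface of a vectorial problem is integral.

\vskip5pt

In this paper we give such a condition, for every potential on a planar domain,
and we show that it is also necessary. Let $W\in C^\infty(\R^m)$ be non-negative,
with a finite, non-empty zero set $\Sigma$, whose points we call \emph{wells}. We
assume throughout that
\begin{equation}\label{hp:W}
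 D^2W>0\ \text{ on }\Sigma,\qquad y\cdot\nabla W(y)>0\ \text{ for } |y|\ge R_0 .
\end{equation}
For $\Omega\subset\R^2$ open and $u\in W^{2,2}_{\rm loc}(\Omega;\R^m)$ we consider
the system
\begin{equation}\label{eq:AC}
 -\eps\Delta u+\frac1\eps\nabla W(u)=f ,
\end{equation}
and for $G\subset\Omega$ we set
\[
 e_\eps(u):=\frac\eps2|\nabla u|^2+\frac1\eps W(u),\qquad
 E(G):=\int_G e_\eps(u)\,\d x,\qquad \F(G):=\frac1\eps\int_G|f|^2\,\d x .
\]
A sequence $(u_k,\eps_k,f_k)$ of solutions is \emph{admissible} if $\eps_k\to0$ and
\begin{equation}\label{hp:adm}
 \sup_k\big(\|u_k\|_{L^\infty(\Omega)}+E_k(\Omega)+\F_k(\Omega)\big)<\infty .
\end{equation}
It is \emph{exact} if moreover $f_k=0$. The bound on $\F_k$ is the one used
in~\cite{NT,RS}. It also holds, along a subsequence, at almost every time of the
gradient flow.

The following compactness statement is due to Bethuel~\cite{B} for exact sequences.
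His estimates were extended to the parabolic forcing in~\cite{DFWW}. We include a
short proof, because we need its ingredients.

\setcounter{theorem}{-1}
\begin{theorem}\label{thm:B}
Every admissible sequence has a subsequence such that
\[
 \frac{2}{\eps_k}W(u_k)\,\d x\ \rightharpoonup^*\ \theta\,\H^1\mres S ,
\]
where $S\subset\Omega$ is relatively closed and $\H^1$-rectifiable and $\theta$ is
bounded below by a positive constant. The maps $u_k$ converge locally uniformly in
$\Omega\setminus S$ to a locally constant map $u_\star$ with values in $\Sigma$.
The varifold $\mathbf v(S,\theta)$ has generalised curvature in $L^2$, and it is
stationary if $\F_k(\Omega)\to0$.
\end{theorem}

Our aim is to identify $\theta$. A \emph{wall from $a^-$ to $a^+$}, where
$a^\pm\in\Sigma$ may coincide, is a bounded, non-constant solution of
\begin{equation}\label{eq:wall}
 \Delta v=\nabla W(v)\ \text{ in }\R^2,\qquad
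 v(x_1,x_2)\to a^\pm\ \text{ as }x_2\to\pm\infty,\ \text{uniformly in }x_1 .
\end{equation}
Its \emph{tension} is
\begin{equation}\label{eq:tension}
 \tau(v):=\int_\R\Big\{\frac12|\partial_2v|^2-\frac12|\partial_1v|^2+W(v)\Big\}
 \,\d x_2 ,
\end{equation}
which does not depend on $x_1$ by the Hamiltonian identity~\cite{Gui}. A wall
depending on $x_2$ only is called a \emph{connection}, and its tension is its
energy. A \emph{chain} from $a_0$ to $a_J$ is a finite list of walls
$v_1,\dots,v_J$, where $v_j$ goes from $a_{j-1}$ to $a_j$. The Morse index of a
solution refers to compactly supported variations, and \emph{stable} means of index
zero. Our main result is the following identity.

\begin{theorem}\label{thm:main}
Let $W$ satisfy~\eqref{hp:W}.
\begin{enumerate}[(i)]
\item Let $S$, $\theta$, $u_\star$ be as in Theorem~\ref{thm:B}. For
$\H^1$-almost every $x\in S$ there is a chain $v_1,\dots,v_J$, joining the values
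of $u_\star$ on the two sides of $S$ at $x$, such that
\begin{equation}\label{eq:identity}
 \theta(x)=\tau(v_1)+\dots+\tau(v_J).
\end{equation}
If the sequence is exact and has bounded Morse index, the walls can be taken stable.
\item Conversely, the sum of the tensions along any chain is the density of a
straight interface which is the limit of an admissible sequence. For a single wall
the sequence can be taken exact, and stable if the wall is stable.
\end{enumerate}
\end{theorem}

\begin{corollary}\label{cor:criterion}
Let $\mathcal G\subset(0,\infty)$ be closed under addition, for instance
$\mathcal G=\{\sigma,2\sigma,\dots\}$. The following are equivalent.
\begin{enumerate}[(a)]
\item $\theta\in\mathcal G$ almost everywhere, for every limit of an exact sequence.
\item $\theta\in\mathcal G$ almost everywhere, for every limit of an admissible
sequence.
\item $\tau(v)\in\mathcal G$ for every wall $v$.
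\end{enumerate}
Likewise, (a) holds for exact sequences of bounded Morse index if and only if (c)
holds for stable walls.
\end{corollary}

The assertion that every solution of~\eqref{eq:wall} is one-dimensional is the
analogue for systems of Gibbons' conjecture. By Corollary~\ref{cor:criterion}, it
implies that $\theta$ is a finite sum of energies of connections. This is useful
because~\eqref{eq:wall} can be studied by comparison arguments, with no gradient
estimate. We carry this out for a large class of potentials. Recall that a closed
convex cone $K\subset\R^m$ is \emph{self-dual} if
$K=\{q: p\cdot q\ge0\text{ for all }p\in K\}$.

\begin{theorem}\label{thm:cone}
Let $W$ satisfy~\eqref{hp:W}, and assume that for some self-dual cone $K$
\begin{equation}\label{hp:cone}
 D^2W(y)[p,q]<0\qquad\text{for all } y\in\R^m\text{ and all }
 p,q\in K\setminus\{0\}\text{ with }p\cdot q=0 .
\end{equation}
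Then the wells can be numbered $a_1,\dots,a_N$ so that $a_{j+1}-a_j\in K$. Up to
translations and reflection in $x_2$, there are exactly $N-1$ walls, namely one
minimising connection from $a_j$ to $a_{j+1}$ for each $j$. In particular, if $N=2$
and $\sigma$ is the energy of the connection, then $\mathbf v(S,\theta/\sigma)$ has
integer multiplicity for every admissible sequence.
\end{theorem}

If $K$ is an orthant, \eqref{hp:cone} says that the system is strictly cooperative.
If $K$ is the self-dual circular cone around a unit vector $\mathbf n$, its
orthogonal pairs are multiples of $\mathbf n+\xi$ and $\mathbf n-\xi$, with
$\xi\perp\mathbf n$ and $|\xi|=1$. Then~\eqref{hp:cone} reads
\begin{equation}\label{hp:soft}
 D^2W(y)[\mathbf n,\mathbf n]<D^2W(y)[\xi,\xi]\qquad
 \text{for all } y \text{ and all unit vectors }\xi\perp\mathbf n .
\end{equation}
This gives a general form to the expectation, expressed in~\cite{DT}, that a
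preferred direction in the potential favours integrality. No symmetry is required,
and~\eqref{hp:cone} is preserved by compactly supported perturbations that are
small in $C^2$. The connections are in general curved, so that all the components
carry energy in the limit. As far as we know, this is the first open class of
vectorial potentials for which integrality is established. For $m=1$ the hypothesis
is empty and we recover scalar integrality in the plane. The proof uses the sliding
method, as do the proofs of Gibbons' conjecture in~\cite{BHM} and, for
Gross-Pitaevskii systems, in~\cite{FSS}.

Next we give an obstruction which can be read from the ordinary differential
equation, and we show that stability of the sequence cannot replace condition~(c).

\begin{theorem}\label{thm:failure}
\begin{enumerate}[(i)]
\item Let $U$ be a connection and $\mathcal L:=-\frac{\d^2}{\d s^2}+D^2W(U)$ on
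$L^2(\R;\R^m)$. Assume that $\ker\mathcal L=\R U'$ and that the lowest eigenvalue
of $\mathcal L$ is negative and simple. Then the densities of limits of exact
sequences fill an interval $(\tau(U)-\eta,\tau(U))$, with $\eta>0$.
\item Let $W(s,w)=\frac14(1-s^2-|w|^2)^2+\frac\alpha2|w|^2$ on $\R\times\mathbb C$,
with $0<\alpha<\frac12$. Then the densities of limits of \emph{stable} exact
sequences contain a non-trivial interval.
\end{enumerate}
\end{theorem}

Finally, we return to ferronematics. For $\beta>0$, the energy of a traceless
symmetric matrix field $\Q$ and a vector field $\M$ is, up to a constant,
\[
 \int_\Omega\Big\{\frac12|\nabla\Q|^2+\frac\eps2|\nabla\M|^2
 +\frac{(|\Q|^2-1)^2}{4\eps^2}+\frac{(|\M|^2-1)^2}{4\eps}
 -\frac\beta\eps\,\Q\M\cdot\M\Big\}\,\d x .
\]
Consider critical pairs satisfying the boundary conditions and the bound on the
potential energy assumed in~\cite{CDS,DT}. The energy of $\Q$ concentrates on a
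finite set $\spt\mu_\star$, and the potential energy of $\M$ converges to a measure
$\zeta_\star=\mathfrak v_\star\H^1\mres\mathfrak S_\star$.

\begin{corollary}\label{cor:ferro}
For every $\beta>0$ and at $\H^1$-almost every point of $\mathfrak S_\star$, the
number $2\mathfrak v_\star$ is a finite sum of tensions of walls of the potential
\[
 h(u):=\tfrac14\big(|u|^2-1-\sqrt2\beta\big)^2+\sqrt2\beta\,u_2^2,\qquad u\in\R^2 .
\]
\end{corollary}

The main theorem of~\cite{DT} follows in a few lines, see Remark~\ref{rk:DT}.

The proof of Theorem~\ref{thm:main} differs from the scalar one, which shows that
the solution is nearly one-dimensional at \emph{most} points of the interface. For
systems this can be false everywhere. We use instead that $\theta$ is an almost
conserved flux, so that it can be computed at a \emph{single} place. We choose the
place where the transition region is thickest. There, either the thickness is
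comparable to $\eps$ and we see a wall, or the interface splits into parallel
interfaces of smaller density, and we argue by induction.

Two limitations should be stated. The argument is confined to two dimensions. It
concerns the potential energy, as in~\cite{DT}, and we make no claim about
equipartition.

\subsection*{Plan of the paper}
Section~\ref{sec:prelim} contains local estimates and the proof of
Theorem~\ref{thm:B}. Section~\ref{sec:flat}, the core of the paper, treats
sequences converging to a segment. Theorem~\ref{thm:main} is deduced in
Section~\ref{sec:main}. Theorems~\ref{thm:cone} and~\ref{thm:failure} and
Corollary~\ref{cor:ferro} are proved in Sections~\ref{sec:cone},
\ref{sec:failure} and~\ref{sec:ferro}.

%=====================================================================
\section{Preliminary results}\label{sec:prelim}
\setcounter{equation}{0}\setcounter{theorem}{0}
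\numberwithin{equation}{section}
\numberwithin{theorem}{section}
\numberwithin{remark}{section}

\subsection{The stress tensor and the transition set}
We fix $M\ge R_0$ and consider solutions of~\eqref{eq:AC} with $|u|\le M$. In
Sections~\ref{sec:prelim}--\ref{sec:main}, the positive constants $c$, $C$ depend
only on $W$ and $M$. We write $Q_r:=(-r,r)^2$.

Choose $\delta_0,\lambda_0>0$ so that the balls $\overline B_{2\delta_0}(a)$,
$a\in\Sigma$, are disjoint and $D^2W\ge\lambda_0$ on them. For $|y|\le M$, $W(y)$
is comparable to $\dist(y,\Sigma)^2$. The \emph{transition set} and the
\emph{stress tensor} of $u$ are
\[
 Z:=\{x:\dist(u(x),\Sigma)\ge\delta_0\},\qquad
 T_{ij}:=e_\eps(u)\,\delta_{ij}-\eps\,\partial_iu\cdot\partial_ju .
\]
The tensor $T$ is symmetric, belongs to $W^{1,1}_{\rm loc}$, and satisfies
\begin{equation}\label{eq:stress}
 |T|\le e_\eps(u),\qquad \operatorname{tr}T=\frac2\eps W(u),\qquad
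 (\dive T)_i=f\cdot\partial_iu,\qquad \int_G|\dive T|\le\big(2E(G)\F(G)\big)^{1/2},
\end{equation}
where $|T|$ is the operator norm. Under the change of variables
$x\mapsto x_0+rx$, the quantities $\eps$, $E$, $\F$ become $\eps/r$, $E/r$, $r\F$.
Integrals of $T$ along lines, and the integral of $|\dive T|$, are unchanged.

\subsection{Local estimates and clearing-out}

\begin{lemma}\label{lem:local}
Assume that $\eps\F(\Omega)\le1$.
\begin{enumerate}[(i)]
\item If $x\in Z$ and $B_\eps(x)\subset\Omega$, then
$\int_{B_\eps(x)}\eps^{-1}W(u)\ge c\eps$.
\item If $\chi:\Omega\to[0,1]$ is Lipschitz, has compact support and vanishes on
$Z$, then
\[
 \int\chi^2e_\eps(u)\le C\eps^2\Big(\F(\spt\chi)
 +\int|\nabla\chi|^2\,\frac{W(u)}\eps\Big).
\]
\item If the $4\eps$-neighbourhood $G'$ of $G$ lies in $\Omega$, then
$E(G)\le C\int_{G'}\eps^{-1}W(u)+C\eps^2\F(G')$.
\end{enumerate}
\end{lemma}

\begin{proof}
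By scaling, let $\eps=1$. Then $\|f\|_{L^2}\le1$, so $u$ has uniform interior
bounds in $W^{2,2}$ and in $C^{0,1/2}$. This gives (i).

Outside $Z$, the well $a(x)$ nearest to $u(x)$ is locally constant and
$\nabla W(u)\cdot(u-a)\ge\lambda_0|u-a|^2$. Testing~\eqref{eq:AC} with
$\chi^2(u-a)$ and using Young's inequality gives (ii).

Finally, $E(B_1(x))\le C\int_{B_3(x)}(W(u)+|f|^2)$. This follows from (ii) if
$Z\cap B_2(x)=\emptyset$, and from (i) and the bound $E(B_1(x))\le C$ otherwise.
Integrating in $x$ over the $1$-neighbourhood of $G$ gives (iii).
\end{proof}

The next lemma is Bethuel's clearing-out property. As in~\cite{B}, the idea is to
use the Pohozaev identity on circles that avoid $Z$.

\begin{lemma}\label{lem:clearing}
There is $\eta_0=\eta_0(W,M)>0$ with the following property. If $r\ge\eps$,
$B_r(x)\subset\Omega$, $E(B_r(x))\le\eta_0r$ and $r\F(B_r(x))\le\eta_0^2$, then
$x\notin Z$.
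\end{lemma}

\begin{proof}
Let $\eps=1$, $x=0$, $N(r):=E(B_r)$ and $\F:=\F(B_r)$. Let $L\ge1$, to be chosen,
and suppose that $r\ge16L$. By Lemma~\ref{lem:local}(i), $Z\cap B_{7r/8}$ is
covered by at most $CN(r)$ discs of radius $2$. Let $I$ be the set of
$s\in(r/2,3r/4)$ with $\dist(\partial B_s,Z)\ge L$. If $\eta_0\le c/L$, then
$|I|\ge r/8$. Apply Lemma~\ref{lem:local}(ii) to
$\chi=\min\{1,L^{-1}\dist(\cdot,Z\cup(\R^2\setminus B_{7r/8}))\}$ to get
\[
 E(\{|x|\in I\})\le C\F+CL^{-2}N(r).
\]
Now test $\dive T$ with the field $|I|^{-1}\,|I\cap(|x|,\infty)|\,x$.
By~\eqref{eq:stress},
\[
 2\int_{B_{r/2}}W(u)\le 8E(\{|x|\in I\})+r\,(2N(r)\F)^{1/2}.
\]
With Lemma~\ref{lem:local}(iii), these inequalities give
$N(r/4)\le\frac18N(r)+Cr^2\F$, once $L$ is fixed large enough. For $\eta_0$ small,
the hypotheses therefore pass from $r$ to $r/4$. After finitely many steps they
hold for a radius in $[1,16L)$. Thus $N(1)\le16L\eta_0$, and $0\notin Z$ by
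Lemma~\ref{lem:local}(i), if $\eta_0$ is small.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:B}}
Pass to a subsequence along which $e_{\eps_k}(u_k)$, $W(u_k)/\eps_k$ and $T_k$
converge to measures $\nu_\star$, $\zeta_\star$ and $T_\star$, and the sets $Z_k$
converge in $\Omega$, in the sense of Kuratowski, to a relatively closed set $S$.

By Lemma~\ref{lem:local}(iii), $\zeta_\star\le\nu_\star\le C\zeta_\star$. By
Lemma~\ref{lem:local}(ii), the energy on compact subsets of $\Omega\setminus S$ is
$O(\eps_k^2)$. Together with the H\"older bound at scale $\eps_k$, this gives the
locally uniform convergence to $u_\star$, along a further subsequence. By
Lemma~\ref{lem:clearing},
\begin{equation}\label{eq:lower}
 \nu_\star(\overline B_r(x))\ge\eta_0r\qquad\text{if } x\in S,\ \
 \overline B_r(x)\subset\Omega,\ \ r\sup_k\F_k(\Omega)\le\eta_0^2 .
\end{equation}
Hence $S=\spt\zeta_\star$ has locally finite length, and $\zeta_\star$ is singular
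with respect to Lebesgue measure. By~\eqref{eq:stress},
\[
 \Big|\int\nabla X:\d T_\star\Big|\le
 C\liminf_k\F_k(\Omega)^{1/2}\,\|X\|_{L^2(\zeta_\star)}\qquad
 \text{for } X\in C^1_c(\Omega;\R^2).
\]
De~Philippis and Rindler~\cite{DR} proved that, if the divergence of a
$2\times2$ matrix-valued measure in the plane is a measure, then the polar of its
singular part has rank at most one. Since $T_\star$ is symmetric with trace
$2\zeta_\star$, we get $T_\star=2\,(t\otimes t)\,\zeta_\star$ for a unit vector
field $t$. The varifold with weight $2\zeta_\star$ and direction $t$ thus has
curvature in $L^2$ and, by~\eqref{eq:lower}, positive density. Allard's
rectifiability theorem~\cite[\S42]{Simon} shows that it is rectifiable, so that
\begin{equation}\label{eq:Tstar}
 T_\star=\theta\,(t\otimes t)\,\H^1\mres S,\qquad t\text{ tangent to }S,\qquad
 \theta\ge\theta_0=\theta_0(W,M)>0 .
\end{equation}
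This proves the theorem.\qed

\medskip
From now on, convergence of an admissible sequence includes that of $T_k$ and
$Z_k$.

\subsection{Walls}
Let $v$ be a bounded solution of $\Delta v=\nabla W(v)$. On an open set $G$ where
$|v-a|\le\delta_0$ for a well $a$, we have $\Delta|v-a|^2\ge2\lambda_0|v-a|^2$.
By comparison and interior estimates,
\begin{equation}\label{eq:decay}
 |v(x)-a|+|\nabla v(x)|\le C\exp\big(-c\dist(x,\partial G)\big)\qquad
 \text{for }x\in G.
\end{equation}
In particular, a wall has a non-empty transition set and converges exponentially to
its limits. Since $\dive T=0$, the vector $\int_\R T\e_1\,\d x_2$ is independent of
$x_1$. Its first component is $\tau(v)$. By~\eqref{hp:W} and the maximum principle,
every wall satisfies $|v|\le R_0$.

%=====================================================================
\section{The density of a flat interface}\label{sec:flat}

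We call a convergent admissible sequence in $Q_1$ \emph{flat} if $\F_k(Q_1)\to0$,
$S=Q_1\cap\{x_2=0\}$ and $\theta$ is constant. We denote by $a^-$ and $a^+$ the
values of $u_\star$ below and above $S$.

\begin{prop}\label{prop:flat}
The density $\theta$ of a flat sequence is the sum of the tensions along a chain
from $a^-$ to $a^+$. If the sequence is exact and stable, the walls are stable.
\end{prop}

\begin{proof}
We argue by induction on the integer part of $\theta/\theta_0$, with $M$ fixed. We
may thus assume the statement for flat sequences of density at most
$\theta-\theta_0$; there are none if $\theta<2\theta_0$. A number
$\delta\in(0,1/25]$, depending only on $W$ and $M$, will be fixed in
Step~\ref{st:energy}. Subsequences are not relabelled.

\setcounter{step}{0}
\begin{step}[The flux]\label{st:flux}
Let $\psi\in C_c^\infty((-\frac14,\frac14);[0,1])$ be equal to $1$ on
$[-\frac18,\frac18]$, and set
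\[
 \Phi_k(s):=\int\psi(x_2)\,T_k(s,x_2)\,\e_1\,\d x_2 .
\]
Then $\Phi_k'=\int(\psi\dive T_k+\psi'\,T_k\e_2)\,\d x_2$. This tends to zero in
$L^1(-\frac12,\frac12)$, by~\eqref{eq:stress} and because no energy concentrates
where $\psi'\neq0$. By~\eqref{eq:Tstar}, $\Phi_k\to\theta\e_1$ as distributions.
Therefore
\begin{equation}\label{eq:flux}
 \Phi_k\to\theta\e_1\qquad\text{uniformly on }[-\tfrac12,\tfrac12].
\end{equation}
\end{step}

\begin{step}[The thickest place]\label{st:pair}
Let $Z_k':=Z_k\cap\overline Q_{1/2}$. Then $h_k:=\max_{Z_k'}|x_2|\to0$, and $Z_k'$
contains points $z^k\to0$. Put $\gamma_k:=(h_k+\eps_k)^{1/2}$, and let $(x^k,y^k)$
maximise
\[
 G_k(x,y):=|x_2-y_2|-\delta|x_1-y_1|-\gamma_k\,(x_1^2+y_1^2)
\]
over $Z_k'\times Z_k'$. Comparison with $(z^k,z^k)$ shows that $x^k,y^k\to0$.
Comparison with the average of $G_k(x^k,x^k)$ and $G_k(y^k,y^k)$ gives
\begin{equation}\label{eq:steep}
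 |x_2^k-y_2^k|\ge\delta\,|x_1^k-y_1^k| .
\end{equation}
Let $\ell_k:=\max\{\eps_k,|x^k-y^k|\}$, which tends to zero. By maximality, for all
$p,q\in Z_k'$,
\[
 |p_2-q_2|-\delta|p_1-q_1|\le\ell_k+\gamma_k\big(|p_1-x_1^k|+|q_1-y_1^k|\big).
\]
We now move the origin to $x^k$ and take $\ell_k$ as the unit of length, keeping
the same notation. We work in $Q_{L_k}$, where $L_k:=1/(3\ell_k)\to\infty$. In the
new variables $0\in Z_k$, $\eps_k\le1$, $\F_k\to0$, $\int|\dive T_k|\to0$, and
$E_k(Q_{L_k})\le C_1L_k$ for some $C_1$ independent of $k$. The cut-off $\psi$
equals $1$ for $|x_2|\le L_k/3$ and vanishes for $|x_2|\ge4L_k/5$, and
\eqref{eq:flux} holds uniformly for $|s|\le L_k$. Moreover,
\begin{equation}\label{eq:thick}
 |p_2-q_2|\le1+\delta|p_1-q_1|+\gamma_k(1+|p_1|+|q_1|)\qquad\text{for }p,q\in Z_k .
\end{equation}
Taking $q=0$ we obtain, for large $k$,
\begin{equation}\label{eq:wedge}
 Z_k\subset\{|x_2|\le2+2\delta|x_1|\}.
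\end{equation}
\end{step}

\begin{step}[Linear energy bound]\label{st:energy}
We claim that, for suitable $\delta$ and $r_1\ge4/\delta$, the numbers
\[
 \Lambda_k:=\sup\{E_k(Q_r)/r:\ r_1\le r\le L_k\}
\]
are bounded. We drop the index $k$. The constants $C$ below do not depend on
$\delta$ or $r_1$.

First we estimate the energy far from the axis. For $r_1\le r\le L$, take a
function of $|x_2|/(\delta r+8\delta|x_1|)$ which vanishes when this ratio is at
most $1/2$ and equals $1$ when it is at least $1$. Multiply it by a cut-off between
$Q_{4L/5}$ and $Q_L$. The product vanishes on $Z$ by~\eqref{eq:wedge}, and its
gradient is at most $C\delta^{-1}(r+|x|)^{-1}$. Summing over dyadic squares gives
$\int_{Q_L}(r+|x|)^{-2}e_\eps(u)\le C\Lambda/r$. So Lemma~\ref{lem:local}(ii)
yields
\begin{equation}\label{eq:far}
 E\big(Q_{4L/5}\cap\{|x_2|\ge\delta r+8\delta|x_1|\}\big)\le
 \mathcal R(r):=C\F+\frac{C\Lambda}{\delta^2r}.
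\end{equation}

Now let $r_1\le r\le L/12$. Fix $\chi\in C_c^\infty((-3,3);[0,1])$ equal to $1$ on
$[-2,2]$, and let $\chi_r(x):=\chi(x_1/r)\chi(x_2/r)$. In the strip $|x_1|\le3r$,
the estimate~\eqref{eq:far} covers the region $25\delta r\le|x_2|<4L/5$. Replacing
$\chi(x_2/r)$ by $\psi$ and using~\eqref{eq:flux}, we get for large $k$
\[
 \int\chi_rT_{11}\le6(\theta+1)r+\mathcal R(r).
\]
Testing $\dive T$ with $\chi_rx_2\e_2$, we get
\[
 \int\chi_rT_{22}\le C\int_{Q_{3r}}\frac{|x_2|}r\,e_\eps(u)+3r\int|\dive T|
 \le C\delta\Lambda r+C\mathcal R(r)+r .
\]
The sum of the two left-hand sides is $2\int\chi_rW(u)/\eps$. Hence, by
Lemma~\ref{lem:local}(iii),
\[
 \frac{E(Q_r)}r\le C(\theta+1)+C\Big(\delta+\frac1{\delta^2r_1^2}\Big)\Lambda .
\]
Fix $\delta$, and then $r_1$, so that the coefficient of $\Lambda$ is at most
$1/2$. For $r\ge L/12$ we have $E(Q_r)/r\le12C_1$. The claim follows.
\end{step}

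\begin{step}[The limit lies in a horizontal strip]\label{st:strip}
We may assume that $\eps_k\to\eps_\infty\in[0,1]$ and that $Z_k$ converges to a
closed set $Z_\infty\ni0$. By~\eqref{eq:thick},
$|p_2-q_2|\le1+\delta|p_1-q_1|$ on $Z_\infty$. Therefore the $\delta$-Lipschitz
function $g(s):=\inf_{p\in Z_\infty}(p_2+\delta|s-p_1|)$ is finite, and
\begin{equation}\label{eq:band}
 Z_\infty\subset\{g(x_1)\le x_2\le g(x_1)+1\}.
\end{equation}
By Step~\ref{st:energy}, we may assume that $T_k$ converges to a divergence-free
measure $T$ on $\R^2$. Since $\limsup_k\mathcal R_k(r)\to0$ as $r\to\infty$,
no flux is lost at $x_2=\pm\infty$. Thus~\eqref{eq:flux} and~\eqref{eq:far} give
\begin{equation}\label{eq:limflux}
 \int\phi(x_1)\,\d T_{11}=\theta\int\phi,\qquad \int\phi(x_1)\,\d T_{12}=0
 \qquad\text{for }\phi\in C_c(\R).
\end{equation}

If $\eps_\infty>0$, a subsequence of $u_k$ converges, locally uniformly and in
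$W^{1,2}_{\rm loc}$, to an entire solution $v$ of~\eqref{eq:AC} with
$\eps=\eps_\infty$ and $f=0$. Its stress tensor is $T$, and it stays within
$\delta_0$ of $\Sigma$ outside $Z_\infty$. By~\eqref{eq:decay}, $T$ decays
exponentially in $|x_2-g(x_1)|$, uniformly in $x_1$. If $\eps_\infty=0$,
Theorem~\ref{thm:B} applies on every square, so $T$ has the form~\eqref{eq:Tstar}
with $S=Z_\infty$. Then $T\ge0$, and $T$ is supported in the band~\eqref{eq:band}.
In both cases there is a constant $C_2$ such that
\[
 \Big|\int\phi(x_1)\,\big(x_2-g(x_1)\big)\,\d T_{11}\Big|\le C_2\int|\phi| .
\]
Test $\dive T=0$ with $\phi(x_1)x_2\e_1$ and use~\eqref{eq:limflux}. We find
$\int\phi'(x_1)x_2\,\d T_{11}=0$, so that
$\int\phi(x_1)x_2\,\d T_{11}=m_0\int\phi$ for a constant $m_0$. It follows that
$|m_0-\theta g|\le C_2$. Thus $g$ is bounded, and $Z_\infty$ lies in a horizontal
strip.
\end{step}

\begin{step}[Conclusion]
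By~\eqref{eq:wedge} and connectedness, the well nearest to $u_k$ is $a^+$ above the
region in~\eqref{eq:wedge} and $a^-$ below it.

Suppose that $\eps_\infty>0$. By Step~\ref{st:strip}, \eqref{eq:decay}
and~\eqref{eq:limflux}, the map $v(\eps_\infty\,\cdot)$ is a wall from $a^-$ to
$a^+$ with tension $\theta$. It is stable if the maps $u_k$ are, since the
convergence is locally uniform.

Suppose that $\eps_\infty=0$. For $\phi\in C_c^\infty(\R)$, two integrations by
parts give
\[
 \int\phi(x_1/R)\,\d T_{22}=\frac1{2R^2}\int\phi''(x_1/R)\,x_2^2\,\d T_{11}
 =O(1/R)\qquad\text{as }R\to\infty,
\]
because $x_2$ is bounded on $\spt T$. As $T\ge0$, we deduce $T_{22}=T_{12}=0$, and
then $\partial_1T_{11}=0$. In view of~\eqref{eq:Tstar} and~\eqref{eq:limflux},
$Z_\infty$ is a finite union of horizontal lines, with constant densities
$\theta_j\ge\theta_0$ whose sum is $\theta$.

There are at least two lines. Indeed, $\eps_\infty=0$ means that the unit of length
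was $|x^k-y^k|$ for large $k$. So $Z_\infty$ contains, besides the origin, a point
$y$ with $|y|=1$, and $y_2\ne0$ by~\eqref{eq:steep}. Hence
$\theta_j\le\theta-\theta_0$ for every $j$.

The restriction of $u_k$ to a small square centred on the $j$-th line is, after
rescaling, a flat sequence of density $\theta_j$. It is exact and stable if $u_k$
is. By the inductive hypothesis, $\theta_j$ is the sum of the tensions along a
chain joining the wells below and above that line. Concatenating these chains from
bottom to top completes the proof.\qedhere
\end{step}
\end{proof}

%=====================================================================
\section{Proof of Theorem~\ref{thm:main}}\label{sec:main}

\begin{proof}[Proof of (i)]
At $\H^1$-almost every $x\in S$, the measure $\theta\H^1\mres S$ has an approximate
tangent line with multiplicity $\theta(x)$. Take coordinates in which $x=0$ and
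this line is $\{x_2=0\}$. By~\eqref{eq:lower} and $\nu_\star\le C\zeta_\star$, the
points $\pm s\e_2$ are not in $S$ for small $s>0$. This defines the values
$a^\pm:=u_\star(\pm s\e_2)$ on the two sides of $S$.

Let $r_j\to0$. If $k_j$ increases fast enough, the maps $u_{k_j}(r_j\,\cdot)$ have
parameters $\eps_{k_j}/r_j\to0$, and twice their potential energy converges to
$\theta(x)\H^1\mres\{x_2=0\}$. Their energy in $Q_1$ is bounded, since
$\nu_\star\le C\zeta_\star$. Their forcing is at most
$r_j\F_{k_j}(\Omega)\to0$, and their values at $\pm\e_2/2$ tend to $a^\pm$. A
subsequence is therefore flat, and Proposition~\ref{prop:flat}
gives~\eqref{eq:identity}.

Now let the sequence be exact, with Morse index at most $I$. Among any $I+1$
disjoint discs, each $u_k$ is stable in at least one. So every point, with at most
$I$ exceptions, has a neighbourhood in which a subsequence is stable. At such a
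point we choose $k_j$ within that subsequence.
\end{proof}

\begin{proof}[Proof of (ii)]
Given a chain $v_1,\dots,v_J$ through the wells $a_0,\dots,a_J$, define on $Q_1$
\[
 u_\eps(x):=a_0+\sum_{j=1}^J
 \Big\{v_j\Big(\frac{x-j\sqrt\eps\,\e_2}\eps\Big)-a_{j-1}\Big\}.
\]
By~\eqref{eq:decay}, at each point all the summands but at most one are within
$O(e^{-c/\sqrt\eps})$ of their limits. So $u_\eps$ solves~\eqref{eq:AC} with
$f=O(\eps^{-1}e^{-c/\sqrt\eps})$, and its energy is bounded and concentrates on
$\{x_2=0\}$. Moreover $\int T_{11}\,\d x_2\to\sum_j\tau(v_j)$ uniformly in $x_1$.
By~\eqref{eq:Tstar}, the limiting density is $\sum_j\tau(v_j)$. It is positive,
because the transition sets accumulate at the origin. If $J=1$, then $f=0$, and
$u_\eps$ is stable whenever $v_1$ is.
\end{proof}

Corollary~\ref{cor:criterion} follows at once: (b) contains (a), (a) implies (c) by
part (ii), and (c) implies (b) by part (i). The stable case is identical.

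\begin{remark}
All tensions are at least $\theta_0(W,R_0)$. Hence the set of all densities is
locally finite if and only if the set of tensions is. In that case, by~\cite{AA},
the limit of an exact sequence is a locally finite union of segments.
\end{remark}

%=====================================================================
\section{Proof of Theorem~\ref{thm:cone}}\label{sec:cone}

We write $y\le z$ if $z-y\in K$, and $y<z$ if $z-y$ lies in the interior of $K$. We
fix a vector $p_0>0$. Since $K$ is self-dual, every $z\in\R^m$ can be written as
$z=z^+-z^-$, where $z^\pm$ is the projection of $\pm z$ onto $K$ and
$z^+\cdot z^-=0$. The projection is firmly non-expansive, so that
$|(z^+)'|^2+|(z^-)'|^2\le|z'|^2$ along any path.

\begin{lemma}\label{lem:comparison}
Let $v,w$ be bounded solutions of $\Delta u=\nabla W(u)$.
\begin{enumerate}[(i)]
\item If $v\le w$ on a connected open set, then there either $v<w$ everywhere or
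$v\equiv w$.
\item Assume that, at each point of $\R^2$, either $v\le w$ or both $v$ and $w$ are
within $\delta_0$ of the same well. Then $v\le w$ on $\R^2$. Here it suffices that
$w$ be continuous and solve the system near each point where $v<w$ fails.
\end{enumerate}
\end{lemma}

\begin{proof}
The difference $z:=w-v$ satisfies $\Delta z=Az$, where
$A:=\int_0^1D^2W(v+tz)\,\d t$.

(i) If $z(x_0)\in\partial K$, there is a unit vector $q\in K$ with
$q\cdot z(x_0)=0$. By~\eqref{hp:cone} and compactness, there are $c',C'>0$ with
$A[p,q]\le C'p\cdot q-c'|p|$ for all $p\in K$. Hence
$\Delta(q\cdot z)\le C'q\cdot z-c'|z|$. The strong maximum principle gives
$q\cdot z\equiv0$, and then $z\equiv0$.

(ii) The function $z\mapsto\frac12|z^-|^2=\frac12\dist(z,K)^2$ is convex and $C^1$,
with gradient $-z^-$. Where $z^-\ne0$ we have $A\ge\lambda_0$. So, in the sense of
distributions,
\[
 \Delta\big(\tfrac12|z^-|^2\big)\ge A[z^-,z^-]-A[z^+,z^-]\ge\lambda_0|z^-|^2 .
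\]
Since $z^-$ is bounded on $\R^2$, it vanishes.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:cone}]
\setcounter{step}{0}
\begin{step}[Order of the wells]
Let $b$ be a well, $y\in\R^m$, and $p:=(y-b)^+$, $q:=(y-b)^-$. Since $W(b)=0$,
\begin{equation}\label{eq:submod}
 W(b+p)+W(b-q)-W(y)=\int_0^1\!\!\int_0^1D^2W(b+sp-tq)[p,q]\,\d s\,\d t\le0,
\end{equation}
and the inequality is strict unless $p=0$ or $q=0$. Taking for $y$ another well, we
see that the wells are totally ordered. The order is strict by
Lemma~\ref{lem:comparison}(i). We decrease $\delta_0$ so that the closed
$\delta_0$-balls around the wells are strictly ordered too.
\end{step}

\begin{step}[Barriers]
We attach a one-dimensional solution $V$ to each well $b$, by minimising
$\mathcal E(V):=\int(\frac12|V'|^2+W(V))$.
\begin{enumerate}[(A)]
\item If $b$ has a successor $b'$, we minimise over paths on $\R$ from $b$ to $b'$.
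\item If $b$ is the largest well, we take a point $z>b$ and minimise over paths on
$(-\infty,0]$ from $b$ to $z$.
\end{enumerate}
By~\eqref{eq:submod}, any competitor satisfies
$\mathcal E(b+(V-b)^+)+\mathcal E(b-(V-b)^-)\le\mathcal E(V)$. The first path is
again a competitor, and the second starts at $b$. Hence $(V-b)^-\to0$ uniformly
along minimising sequences. In case (A), similarly, $(V-b')^+\to0$. Minimising
sequences thus stay away from all the other wells, and the usual direct method for
the connection problem (see e.g.~\cite{AF}) gives a minimiser.

By Lemma~\ref{lem:comparison}(i), it satisfies $V>b$, and also $V<b'$ in case (A).
We fix one minimiser for each pair of consecutive wells. In case (B) we extend $V$
by the constant $z$ on $[0,\infty)$. We write $V_t(x):=V(x_2-t)$.
\end{step}

\begin{step}[Sliding]\label{st:slide}
Let $v$ be a wall from $a^-$ to $a^+$. Since $v\not\equiv a^-$, after replacing $K$
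by $-K$ if necessary we may assume that $v\le a^-$ fails at some point. Let $b$ be
the largest well such that $v\le b$ fails at some point; then $b\ge a^-$. In case
(A) we have $v\le b'$, and so $a^+\le b'$. In case (B) we choose $z$ so that
$z\ge v+p_0$ everywhere.

We first show that $v\le V_t$ for $t$ very negative. In case (A) there is $\eta>0$
such that $v\le b'-\eta p_0$ wherever $|v-b'|\ge\delta_0$. Otherwise a limit of
translates of $v$ would contradict Lemma~\ref{lem:comparison}(i) with $w\equiv b'$.
Hence, in both cases, there is $R>0$ such that for every $t$ the alternative in
Lemma~\ref{lem:comparison}(ii) holds for $v$ and $V_t$ on $\{x_2\ge t+R\}$. We take
$R$ so large that $|V-b|\le\delta_0$ on $(-\infty,-R]$. As $t\to-\infty$, $v$ tends
to $a^-\le b$ uniformly on $\{x_2\le t+R\}$. Since $V>b$ on $[-R,R]$, the
alternative holds on this half-plane as well for $t$ very negative. So $v\le V_t$.

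Let $t^*$ be the largest $t$ for which $v\le V_t$. It is finite, because $V_t\to b$
as $t\to+\infty$. Suppose that $V_{t^*}-v$ stayed at a positive distance from
$\partial K$ on every horizontal strip. Outside a wide strip the alternative in
Lemma~\ref{lem:comparison}(ii) holds for all $t$ near $t^*$, because the limits of
$v$ and $V$ are ordered. The lemma would then give $v\le V_t$ for some $t>t^*$,
which is impossible.

Therefore a sequence of horizontal translates of $v$ converges to a solution
$v_\infty\le V_{t^*}$ such that $V_{t^*}-v_\infty$ meets $\partial K$. In case (B)
this happens in $\{x_2<t^*\}$, so $v_\infty=V_{t^*}$ on that half-plane by
Lemma~\ref{lem:comparison}(i). This contradicts $z\ge v+p_0$. So we are in case
(A), and $v_\infty=V_{t^*}$. In particular $a^-=b$ and $a^+=b'$.
\end{step}

\begin{step}[Conclusion]
Repeat Step~\ref{st:slide} with $-K$ in place of $K$ and $-x_2$ in place of $x_2$.
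We obtain $t_*$ such that $v\ge V_{t_*}$ and $V_{t_*}$ is a limit of horizontal
translates of $v$.

The moment $\int_\R x_2T_{11}\,\d x_2$ of $v$ is bounded in $x_1$, and its
derivative $\int_\R T_{12}\,\d x_2$ is constant. So the moment is constant. By
\eqref{eq:decay} it has the same value for $V_{t^*}$ and for $V_{t_*}$. The moment
of $V_t$ is an affine function of $t$ with slope $\mathcal E(V)>0$. Hence
$t_*=t^*$, and $v=V_{t^*}$. The last assertion of the theorem follows from
Corollary~\ref{cor:criterion}.\qedhere
\end{step}
\end{proof}

\begin{remark}
When $N=2$, Theorem~\ref{thm:main}(i) also shows that $\theta/\sigma$ is odd almost
everywhere where $u_\star$ jumps, and even almost everywhere on the rest of $S$.
\end{remark}

%=====================================================================
\section{Proof of Theorem~\ref{thm:failure}}\label{sec:failure}

By Theorem~\ref{thm:main}(ii), it suffices to construct walls with the required
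tensions.

\begin{proof}[Proof of (i)]
Let $-\omega_0^2$, with $\omega_0>0$, be the lowest eigenvalue of $\mathcal L$, and
let $\psi$ be a normalised eigenfunction. Let $Y$ be the space of maps in
$L^2((\R/2\pi\mathbb Z)\times\R;\R^m)$ which are even in $x_1$ and orthogonal to
$U'(x_2)$. Let $\Pi$ be the orthogonal projection onto $Y$ and $X:=Y\cap W^{2,2}$.
The map $\Psi:\R\times X\to Y$,
\[
 \Psi(\omega,\phi):=\Pi\big(-\omega^2\partial_{11}\phi-\partial_{22}\phi
 +\nabla W(U+\phi)-\nabla W(U)\big),
\]
is smooth and vanishes for $\phi=0$. On the $j$-th Fourier mode,
$D_\phi\Psi(\omega_0,0)$ acts as $j^2\omega_0^2+\mathcal L$. The essential spectrum
of $\mathcal L$ is positive. So $D_\phi\Psi(\omega_0,0)$ has kernel spanned by
$\phi_0:=\psi(x_2)\cos x_1$, and its range is the orthogonal complement of
$\phi_0$. Moreover, $\partial_\omega D_\phi\Psi(\omega_0,0)\phi_0=2\omega_0\phi_0$
is not in the range. The theorem of Crandall and Rabinowitz~\cite{CR} gives a
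smooth curve of zeros $(\omega(t),\phi(t))$ with $\omega(0)=\omega_0$ and
$\phi(t)=t\phi_0+O(t^2)$ in $X$.

The map $w:=U+\phi(t)$ satisfies
$-\omega^2\partial_{11}w-\partial_{22}w+\nabla W(w)=\mu U'$ for some $\mu\in\R$.
Multiplying by $\partial_2w$ and integrating gives $\mu\int U'\cdot\partial_2w=0$,
so $\mu=0$ for small $t$. Thus $v_t(x):=w(\omega(t)x_1,x_2)$ is a wall. We
evaluate~\eqref{eq:tension} at $x_1=0$, where $\partial_1v_t=0$. With $\mathcal E$
as in Section~\ref{sec:cone},
\[
 \tau(v_t)=\mathcal E\big(U+t\psi+O(t^2)\big)
 =\tau(U)-\tfrac12\omega_0^2t^2+O(t^3).
\]
Since $\tau(v_t)$ is continuous in $t$, the claim follows.
\end{proof}

\begin{proof}[Proof of (ii)]
We twist the classical Bloch wall~\cite{STB}. For small $\omega$ let
\[
 \lambda:=(\alpha+\omega^2)^{1/2},\quad A:=(1-2\lambda^2)^{1/2},\quad
 s:=\tanh(\lambda x_2),\quad g:=\sech(\lambda x_2).
\]
The map $v_\omega:=(s,Age^{i\omega x_1})$ satisfies
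$1-|v_\omega|^2=2\lambda^2g^2$, and one checks that it is a wall. Its stress tensor
does not depend on $x_1$, so $T_{22}=0$ and
\[
 \tau(v_\omega)=2\int_\R W(v_\omega)\,\d x_2
 =\frac83\lambda^3+\frac{2\alpha(1-2\lambda^2)}\lambda .
\]
This is not constant on any interval. It remains to prove stability for small
$\omega$.

For a variation $(p,(q+ir)e^{i\omega x_1})$, write $\phi:=(p,q,r)$. The second
variation is
\[
 \int_{\R^2}\big(|\partial_1\phi|^2+4\omega\,q\,\partial_1r\big)\,\d x
 +\int_\R B(\phi(x_1,\cdot))\,\d x_1,
\]
where
\[
 B(\phi):=\int_\R\big\{|\phi'|^2-2\lambda^2g^2|\phi|^2+\lambda^2(q^2+r^2)
 +2(sp+Agq)^2\big\}\,\d x_2 .
\]
The form $B$ has positive essential spectrum and splits into three parts.
\begin{itemize}
\item The part in $r$ is non-negative with kernel $\R g$, because $g>0$ solves
$-g''+(\lambda^2-2\lambda^2g^2)g=0$.
\item Let $p$ be odd and $q$ even. Since $-s''=2\lambda^2g^2s$, we have
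$\int(p'^2-2\lambda^2g^2p^2)=\int s^2((p/s)')^2$. So this part is a sum of three
non-negative terms, and it vanishes only if $p=q=0$.
\item Let $p$ be even and $q$ odd. On $(0,\infty)$, the pair $(p,-q)$ is governed
by a strictly cooperative system, which has the positive solution $(s',-Ag')$. By
the Perron-Frobenius argument this part is non-negative, with kernel spanned by
$(s',Ag')$.
\end{itemize}
Write $\phi=\phi^0+\phi^\perp$ on each vertical line, where $\phi^0$ is the
orthogonal projection onto $\ker B$. The kernel has constant dimension, so
$B(\phi)\ge\gamma\|\phi^\perp\|^2$ with $\gamma>0$ independent of small $\omega$.
As $q^0$ is odd and $r^0$ is even in $x_2$,
\[
 \Big|\int q\,\partial_1r\Big|
 =\Big|\int q^\perp\partial_1r-\int\partial_1q^0\,r^\perp\Big|
 \le2\|\phi^\perp\|_{L^2(\R^2)}\|\partial_1\phi\|_{L^2(\R^2)} .
\]
The second variation is therefore non-negative when $16\omega^2\le\gamma$.
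\end{proof}

%=====================================================================
\section{Proof of Corollary~\ref{cor:ferro}}\label{sec:ferro}

We work in a ball $B\subset\!\subset\Omega\setminus\spt\mu_\star$, identify $\R^2$
with $\mathbb C$, and drop the subscripts $\eps$. Constants are independent of
$\eps$. For small $\eps$ we have $\rho:=|\Q|\ge1/2$ in $B$. Let $e^{i\varphi}$ be a
unit eigenvector of $\Q$ for its positive eigenvalue, and write
$\M=e^{i\varphi}u$. Put $\kappa_\star:=\frac\beta{2\sqrt2}(1+\sqrt2\beta)$. We use
the following facts from~\cite[Section~1]{DT}, which hold for all $\beta>0$:
\begin{gather}
 \rho+|\M|+\eps|\nabla\M|\le C,\qquad
 \|\nabla\varphi\|_{L^4(B)}+\|\nabla\rho\|_{L^4(B)}
 +\Big\|\frac{\rho-1}\eps\Big\|_{L^4(B)}\le C,\label{eq:DT1}\\
 \int_B\Big\{\eps|\nabla\M|^2+\eps|\nabla u|^2+\frac{h(u)}\eps\Big\}\le C,\qquad
 \int_B\Big(\frac{\rho-1}\eps-\kappa_\star\Big)^2\le C\eps,\label{eq:DT2}
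\end{gather}
and $h(u)/\eps\rightharpoonup^*\zeta_\star$ in $B$. The last inequality is
\cite[Lemma~1.1]{DT}. In these variables, the Euler-Lagrange equations give
\begin{gather}
 -\eps\Delta u+\frac1\eps\nabla h(u)=g+\sqrt2\beta\,\frac{\rho-1}\eps\,\bar u,\qquad
 g:=\eps\big(2i\nabla\varphi\cdot\nabla u+iu\Delta\varphi-|\nabla\varphi|^2u\big),
 \label{eq:u}\\
 4\dive(\rho^2\nabla\varphi)=-\eps\dive(\M\times\nabla\M)
 =-\frac{2\sqrt2\beta}\eps\,\rho\,u_1u_2 .\label{eq:phi}
\end{gather}

\setcounter{step}{0}
\begin{step}[The term $g$]
We claim that $\eps^{-1}\int_{B'}|g|^2\le C$ on any smaller ball
$B'\subset\!\subset B$. Since $u_2^2\le Ch(u)$, it follows from \eqref{eq:DT1},
\eqref{eq:DT2} and~\eqref{eq:phi} that $\eps\int_B|\Delta\varphi|^2\le C$.

By~\eqref{eq:phi} we also have $\Delta\varphi=\dive G$, where
$G:=(1-\rho^2)\nabla\varphi-\frac\eps4\M\times\nabla\M$ satisfies
$\int_B|G|^2\le C\eps$. So $\varphi=\varphi_0+\varphi_1$, where
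$\varphi_1\in W^{1,2}_0(B)$ has $\int_B|\nabla\varphi_1|^2\le C\eps$, and
$\varphi_0$ is harmonic with $|\nabla\varphi_0|\le C$ in $B'$. Therefore
\[
 \eps\int_{B'}|\nabla\varphi|^2|\nabla\M|^2\le
 C\eps\int_B|\nabla\M|^2+\frac C\eps\int_B|\nabla\varphi_1|^2\le C .
\]
Since $|\nabla u|\le|\nabla\M|+C|\nabla\varphi|$, the claim follows.
\end{step}

\begin{step}[Conclusion]
As in~\cite{DT}, we absorb $\kappa_\star$ by a dilation. Let
$\widetilde u:=(1-\eps b)u$, where $2b(1+\sqrt2\beta)=\sqrt2\beta\kappa_\star$. We
have $\nabla h(u)=(|u|^2-1)u-\sqrt2\beta\bar u$. By~\eqref{eq:u}, $\widetilde u$
solves~\eqref{eq:AC} with $W=h$ and
\[
 \frac f{1-\eps b}=g+\sqrt2\beta\Big(\frac{\rho-1}\eps-\kappa_\star\Big)\bar u
 +\big(\sqrt2\beta\kappa_\star\bar u-2b|u|^2u\big)+\eps b^2|u|^2u .
\]
The third term vanishes at both wells of $h$, so its square is at most $Ch(u)$. By
Step~1 and~\eqref{eq:DT2}, $\widetilde u$ is an admissible sequence in $B'$.
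Moreover, $\eps^{-1}|h(\widetilde u)-h(u)|\le C(h(u)^{1/2}+\eps)\to0$ in $L^1$. Its
limiting density is thus $2\mathfrak v_\star$, and Theorem~\ref{thm:main}
applies.\qed
\end{step}

\begin{remark}\label{rk:DT}
A wall $v=(v_1,v_2)$ of $h$ satisfies $\Delta v_2=(|v|^2-1+\sqrt2\beta)v_2$. If
$\sqrt2\beta\ge1$, then $v_2^2$ is bounded and subharmonic in the plane, hence
constant, hence zero. By Theorem~\ref{thm:cone} with $m=1$, $v_1$ is the scalar
connection. Its energy is $2\sigma_\beta$, with
$\sigma_\beta=\frac{\sqrt2}3(1+\sqrt2\beta)^{3/2}$. Thus
$\mathfrak v_\star/\sigma_\beta$ is an integer almost everywhere, which for
$\sqrt2\beta>1$ is the integrality theorem of~\cite{DT}.
\end{remark}

\end{document}
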